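\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\cH{{\mathcal H}}
\newcommand\cG{{\mathcal G}}
\newcommand\rk{\operatorname{rk}}
\newcommand\im{\operatorname{im}}
\newcommand\tr{\operatorname{tr}}
\newcommand\fib{\operatorname{fib}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}
\title[Generic vanishing for unitary local systems]{Generic vanishing for unitary local systems \\ and the first Betti numbers of K\"ahler covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a compact K\"ahler manifold $X$ and a homomorphism with dense image from $\pi_1(X)$ to a compact group $K$, we bound the first cohomology of $X$ with coefficients in the irreducible representations of $K$. This is done by multiplying holomorphic forms along the leaves of the associated flat bundle. We deduce a generic vanishing theorem in degree one for non-abelian $K$. For finite $K$, we show that the first Betti number of a Galois cover of degree $d$ comes from the fibrations of $X$ over curves, up to an error $O(\sqrt d)$ whose exponent is optimal. For a simple Lie group $K$ and large Shafarevich dimension, only finitely many irreducible representations have nonzero first cohomology.
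\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $X$ be a connected compact K\"ahler manifold of dimension $n\ge2$ with fundamental group $\Gamma$. The first cohomology of rank one local systems on $X$ is well understood. By the work of Green--Lazarsfeld \cite{GL} and Beauville \cite{Be}, all but finitely many of the unitary characters with nonzero $H^1$ come from fibrations of $X$ over curves. This controls the first Betti numbers of the abelian covers of $X$.

The proofs of these results deform the character. That method is not available for the representations of a non-abelian finite quotient of $\Gamma$, or for the symmetric powers of a fixed unitary local system, because these form discrete families of unbounded rank. Two questions arise. Does $H^1$ still vanish for most members of such a family, once the fibrations are accounted for? How fast can the first Betti number grow in the finite covers of $X$?

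The closest general result is due to Gromov \cite{Gr1} (cf. \cite{ABR}): the first $L^2$-Betti number of $\Gamma$ is zero unless $\Gamma$ is commensurable, up to finite kernels, with a surface group. By L\"uck's theorem \cite{Lu}, $b_1$ is then sublinear in the degree along normal towers with trivial intersection. This gives neither a rate nor the vanishing of any individual cohomology group. For congruence covers of compact arithmetic complex hyperbolic surfaces, Sarnak and Xue \cite{SX} predicted the exponent $1/2$ and proved the exponent $7/12$, and Marshall \cite{Ma} obtained $3/8$ by endoscopy. These arguments use the arithmetic of the lattice.

We answer both questions for every compact K\"ahler manifold. Our results concern cohomology of degree one with unitary coefficients, and we make no claim in higher degrees.

Our main technique is to regard twisted holomorphic forms on $X$ as ordinary holomorphic forms along the leaves of a flat principal bundle, where they can be multiplied. We prove that a space of $q$ such 1-forms has at least $q^2/4$ independent wedge products, unless more than half of it comes from a curve (cf. Propositions \ref{prop:products} and \ref{prop:leaves}). The products are then counted by representation theory. The link between vanishing products and fibrations is that of the Castelnuovo--de Franchis theorem (cf. \cite{Cat}). The normalization of bases that we use is modeled on the balancing argument of \cite{BLY} and on operator scaling \cite{Gu}.

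\subsection{The square root bound}
By a \emph{fibration} we mean a surjective holomorphic map $f\colon X\to C$ with connected fibers onto a compact Riemann surface. The fundamental group of a smooth fiber maps onto a normal subgroup $N_f\subset\Gamma$, and $\Gamma_f:=\Gamma/N_f$ is the orbifold fundamental group of the base.

Fix a compact group $K$ and a homomorphism $\varphi\colon\Gamma\to K$ with dense image. An irreducible representation $\rho$ of $K$, of dimension $d_\rho$, defines a unitary local system $V_\rho$ on $X$. Let
$$H^1_{\fib}(X,V_\rho)\subset H^1(X,V_\rho)=H^1(\Gamma,V_\rho)$$
be the sum of the images of $H^1(\Gamma_f,V_\rho)$, over all fibrations $f$ such that $N_f$ acts trivially on $V_\rho$. Define
$$e(\rho):=\dim H^1(X,V_\rho)/H^1_{\fib}(X,V_\rho).$$
For a finite set $\Sigma$ of irreducible representations, let $\|\Sigma\|:=\sum_{\rho\in\Sigma}d_\rho^2$. Let $\Sigma^k$ be the set of irreducible constituents of the products $\rho_1\otimes\cdots\otimes\rho_k$ with $\rho_i\in\Sigma$. Throughout, $r\ge1$ is the number of relations in a fixed finite presentation of $\Gamma$. The following is proven in Section \ref{sec:main}.

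\begin{theorem}[Square root bound]\label{thm:main}
For every finite set $\Sigma$ of irreducible representations of $K$,
$$\sum_{\rho\in\Sigma}d_\rho\,e(\rho)\le4\sqrt{r\,\|\Sigma^2\|}.$$
\end{theorem}

By comparison, counting cochains only bounds the left hand side by a multiple of $\|\Sigma\|$. In our applications $\|\Sigma^2\|$ and $\|\Sigma\|$ have the same order of magnitude.

\subsection{Finite covers}
Let $X_G\to X$ be a connected unramified Galois cover with finite group $G$. Then $b_1(X_G)=\sum_\rho d_\rho\, h^1(X,V_\rho)$. The contribution of the fibrations of $X$ to this sum is
$$b_1^{\fib}(X_G):=\sum_\rho d_\rho\dim H^1_{\fib}(X,V_\rho).$$

\begin{theorem}[Galois covers]\label{thm:galois}
We have
$$0\le b_1(X_G)-b_1^{\fib}(X_G)\le4\sqrt{r|G|},$$
and the exponent $1/2$ cannot be lowered. If $D$ is the largest degree of an irreducible representation of $G$, then
$$\sum_{e(\rho)\ne0}\frac{d_\rho^2}{|G|}\le\frac{4\sqrt r\,D}{\sqrt{|G|}}.$$
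\end{theorem}

The last inequality is a generic vanishing theorem for the Plancherel measure. For the symmetric group on $m$ letters, its right hand side is $O(e^{-c\sqrt m})$ for some $c>0$, by \cite{VK}. For $G=SL_2(\mathbb F_\ell)$ with $\ell\ge5$ prime, each nontrivial irreducible representation has degree at least $(\ell-1)/2$. The first inequality then shows that $e(\rho)\neq0$ for only $O(\sqrt\ell)$ of the $\ell+4$ irreducible representations. For covers that need not be Galois we have a dichotomy.

\begin{theorem}[Gap]\label{thm:gap}
Exactly one of the following holds.
\begin{enumerate}
\item A finite index subgroup of $\Gamma$ surjects onto the fundamental group of a closed orientable surface of genus at least $2$. In this case $b_1$ grows linearly in the degree along some sequence of finite covers.
\item Every connected unramified cover $X'\to X$ of finite degree $d$ satisfies $b_1(X')\le4\sqrt{rd}$.
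\end{enumerate}
\end{theorem}

\subsection{Connected groups}
Suppose now that $K$ is a connected compact Lie group of positive dimension. We index its irreducible representations by their highest weights $\lambda$, and fix a Weyl invariant Euclidean norm $|\lambda|$. Densities are taken with respect to the balls $|\lambda|\le R$. We call $K$ simple if its Lie algebra is simple.

\begin{theorem}[Generic vanishing]\label{thm:GV}
We have
$$\sum_{|\lambda|\le R}d_\lambda\,e(\lambda)=O\big(R^{\dim K/2}\big),$$
and $e(\lambda)=0$ for a set of dominant weights of density one. If $K$ is simple and $\Gamma\to K/Z(K)$ factors through no $\Gamma_f$, then
$$H^1(X,V_\lambda)=0$$
for a set of $\lambda$ of density one. If moreover $K=SU(2)$, the number of $k\le R$ with $H^1(X,\Sym^k\C^2)\ne0$ is $O(\sqrt R)$.
\end{theorem}

The exponent improves when $\varphi$ is further from factoring through a curve. Consider the compact irreducible subvarieties $Z\subset X$ whose normalization $Z^\nu$ has $\varphi(\pi_1(Z^\nu))$ finite. Let $s(\varphi)$ be the least integer $s$ such that the union of those $Z$ of codimension $s$ is not a null set. This is the dimension of the Shafarevich variety of $\varphi$ in the sense of Campana \cite{Cam} and Koll\'ar \cite{Ko}. For $K$ simple, let $\kappa(K)$ be the least dimension of $K_\C/Q$ for a proper parabolic subgroup $Q$.

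\begin{theorem}[Finiteness]\label{thm:finite}
If $K$ is simple and $s=s(\varphi)$, then
$$\sum_{|\lambda|\le R}d_\lambda\,h^1(X,V_\lambda)=O\big(R^{\dim K/s}\big).$$
If $s>\dim K/\kappa(K)$, then $H^1(X,V_\lambda)=0$ for all but finitely many $\lambda$. For $K=SU(m)$ this condition reads $s\ge m+2$.
\end{theorem}

This may be compared with Raghunathan's vanishing theorem for cocompact lattices \cite{Ra}. Here $X$ is not assumed to be locally symmetric.

\subsection{Glossary of notation}
\begin{itemize}
\item $\omega$, $\wt X$: \qquad a K\"ahler form on $X$, and the universal cover of $X$.
\item $H^{k,0}(\rho)$: \qquad the space $H^0(X,\Omega_X^k\otimes V_\rho)$.
\item $P$: \qquad the flat principal $K$-bundle defined by $\varphi$.
\item $\cH^k$: \qquad the leafwise holomorphic $k$-forms on $P$ given by \eqref{eq:PW}.
\item $\rk(U)$: \qquad the generic rank of a subspace $U\subset\cH^1$.
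\item $U^k$: \qquad the image of $\Lambda^kU\to\cH^k$.
\end{itemize}

\section{Unitary local systems--recap}\label{sec:recap}

\subsection{Hodge theory}
Let $V$ be a unitary local system on $X$. Holomorphic forms with values in $V$ are closed and inject into $H^*(X,V)$, and
\begin{equation}\label{eq:hodge}
H^1(X,V)=H^0(X,\Omega_X^1\otimes V)\oplus\overline{H^0(X,\Omega_X^1\otimes\overline V)}.
\end{equation}
If a triangulation of $X$ has $c_k$ simplices of dimension $k$, then
\begin{equation}\label{eq:cells}
\dim H^k(X,V)\le c_k\dim V,\qquad \dim H^2(\Gamma,V)\le r\dim V.
\end{equation}
The second bound holds because $\Gamma$ has a classifying space with $r$ cells of dimension two. A cup product of two classes of degree one on $X$ comes from the second cohomology of $\Gamma$.

\subsection{Forms on the flat bundle}
A finite set of representations of $K$ factors through a Lie quotient. We may therefore assume from now on that $K$ is a compact Lie group, possibly disconnected. Let
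$$P:=\Gamma\backslash(\wt X\times K),\qquad \gamma\cdot(x,g)=(\gamma x,\varphi(\gamma)g).$$
This compact manifold is foliated by the images of the $\wt X\times\{g\}$. Each leaf is a covering of $X$, and is dense in $P$ because $\varphi(\Gamma)$ is dense in $K$. All forms on $P$ will be smooth forms along the leaves, and $d$ will be the leafwise differential. Forms of top degree are integrated over $P$ using the Haar measure of $K$, and Stokes' formula holds.

An element $a\in H^{k,0}(\rho)$ is an equivariant $V_\rho$-valued holomorphic form on $\wt X$. For $\ell\in V_\rho^*$, the formula
$$a_\ell(x,g):=\ell\big(\rho(g)^{-1}a_x\big)$$
defines a leafwise holomorphic closed form on $P$. Since matrix coefficients are linearly independent, this identifies
\begin{equation}\label{eq:PW}
\cH^k:=\bigoplus_\rho H^{k,0}(\rho)\otimes V_\rho^*
\end{equation}
with a space of forms on $P$. These spaces form an algebra, because
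\begin{equation}\label{eq:mult}
a_\ell\wedge a'_{\ell'}=(a\wedge a')_{\ell\otimes\ell'}.
\end{equation}
The right translation action of $K$ on $P$ induces the natural action on the factors $V_\rho^*$. Hence the $K$-invariant subspaces of $\cH^1$ are those of the form $\bigoplus U_\rho\otimes V_\rho^*$ with $U_\rho\subset H^{1,0}(\rho)$.

For a finite dimensional $U\subset\cH^1$ and $p\in P$, let $U|_p$ be the space of values at $p$. Put $\rk(U):=\max_p\dim U|_p\le n$.

\begin{lemma}\label{lem:rank}
A nonzero element of $\cH^k$ vanishes identically on no leaf and on no nonempty open set. The maximum defining $\rk(U)$ is attained on a dense open set, and
$$\rk(U+U')+\rk(U\cap U')\le\rk(U)+\rk(U').$$
\end{lemma}
\begin{proof}
A form vanishing on a nonempty open set vanishes on a leaf by the identity theorem, and a form vanishing on a leaf is zero by density. Applying this to wedge products of elements of $U$ gives the second claim. For the inequality, evaluate at a point $p$ where all four ranks are attained, and use $(U\cap U')|_p\subset U|_p\cap U'|_p$.
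\end{proof}

\section{Products of leafwise 1-forms}

The goal of this section is the following estimate.

\begin{prop}\label{prop:products}
Let $W\subset\cH^1$ have finite dimension $q>0$, and let $1\le k\le n$. Suppose that
\begin{equation}\label{eq:ss}
\dim U\le\frac qk\,\rk(U)\qquad\text{for every subspace }U\subset W\text{ with }\rk(U)<k.
\end{equation}
Then $\dim W^k\ge(q/k)^k$.
\end{prop}

Taking $U=W$ shows that \eqref{eq:ss} forces $\rk(W)\ge k$.

\subsection{Balanced bases}
Give $\cH^k$ the inner product
$$\langle\sigma,\sigma'\rangle:=i^{k^2}\int_P\sigma\wedge\overline{\sigma'}\wedge\omega^{n-k}.$$
For a basis $\alpha=(\alpha_1,\dots,\alpha_q)$ of $W$, put $\theta_\alpha:=i\sum_j\alpha_j\wedge\bar\alpha_j$ and
\begin{equation}\label{eq:t}
t(\alpha):=\int_P\theta_\alpha^k\wedge\omega^{n-k}=k!\sum_{|I|=k}\|\alpha_I\|^2,
\end{equation}
where $\alpha_I:=\bigwedge_{j\in I}\alpha_j\in\cH^k$. Fix a volume element on $W$, and let $t_0$ be the infimum of $t(\alpha)$ over the bases of determinant one.

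\begin{lemma}\label{lem:positive}
If \eqref{eq:ss} holds, then $t_0>0$.
\end{lemma}
\begin{proof}
Suppose $t_0=0$. By \eqref{eq:t}, the $SL(W)$-orbit of the multiplication map $\Lambda^kW\to W^k$ has $0$ in its closure. The Hilbert--Mumford criterion \cite[Theorem 2.1]{MFK} gives a basis $\alpha$ and integers $w_1\ge\dots\ge w_q$ with sum zero, such that
\begin{equation}\label{eq:HM}
\alpha_I\ne0\quad\Longrightarrow\quad\sum_{j\in I}w_j<0.
\end{equation}
Let $U_i$ be the span of $\alpha_1,\dots,\alpha_i$. For $1\le j\le k$, let $i_j$ be the least $i$ with $\rk(U_i)=j$, and put $I=\{i_1,\dots,i_k\}$. Evaluating at a point where every $U_i$ attains its rank shows that $\alpha_I\ne0$.

Applying \eqref{eq:ss} to $U_{i_j-1}$ gives $i_j-1\le(j-1)q/k$. The step function $w(x):=w_{\lfloor x\rfloor+1}$ on $[0,q)$ is non-increasing. Therefore,
$$\sum_{j=1}^kw_{i_j}\ge\sum_{j=1}^kw\Big(\frac{(j-1)q}k\Big)\ge\frac kq\int_0^qw(x)\,dx=0,$$
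which contradicts \eqref{eq:HM}.
\end{proof}

\begin{lemma}\label{lem:balanced}
Suppose that \eqref{eq:ss} holds, and let $b>k/q$. There is a basis $\alpha$ of $W$ with the following property. If $\beta_1,\dots,\beta_k\in W$ are orthonormal for the inner product that makes $\alpha$ orthonormal, then in $\cH^k$
$$\|\beta_1\wedge\dots\wedge\beta_k\|^2\le b^k\sum_{|I|=k}\|\alpha_I\|^2.$$
\end{lemma}
\begin{proof}
Let $0<\epsilon<1/2$. By Lemma \ref{lem:positive}, there is a basis $\alpha$ of determinant one with $t:=t(\alpha)\le(1+\epsilon^2)t_0$. Put
$$\theta:=\theta_\alpha,\qquad \eta:=i\sum_{j=1}^k\beta_j\wedge\bar\beta_j,\qquad m_j:=\int_P\eta^j\wedge\theta^{k-j}\wedge\omega^{n-k}.$$
Complete the $\beta_j$ to an orthonormal basis $\beta$. After changing one phase it has determinant one, and $\theta_\beta=\theta$. In particular $0\le\eta\le\theta$, so $0\le m_j\le m_0=t$.

Multiply $\beta_1,\dots,\beta_k$ by $(1-\epsilon)^{1/2}$, and then all the $\beta_j$ by $(1-\epsilon)^{-k/(2q)}$. The new basis has determinant one, and its form is $(1-\epsilon)^{-k/q}(\theta-\epsilon\eta)$. By the definition of $t_0$,
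$$\frac{(1-\epsilon)^{k^2/q}}{1+\epsilon^2}\,t\le\int_P(\theta-\epsilon\eta)^k\wedge\omega^{n-k}\le t-k\epsilon\, m_1+2^k\epsilon^2t.$$
Thus $m_1/t\le k/q+O(\epsilon)$, with a constant depending only on $k$ and $q$. For $\epsilon$ small we get $m_1\le bt$ for every choice of the $\beta_j$. Proposition \ref{prop:KT} now gives $m_k\le b^kt$. Since $m_k=k!\,\|\beta_1\wedge\dots\wedge\beta_k\|^2$, the claim follows from \eqref{eq:t}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:products}}
Fix $b>k/q$ and a basis as in Lemma \ref{lem:balanced}, and give $\Lambda^kW$ the induced inner product. Let $\mu\colon\Lambda^kW\to W^k$ be the multiplication map, and let $T:=\mu^*\mu$. This is a positive semidefinite operator of rank $\dim W^k$ and of trace $\sum\|\alpha_I\|^2>0$. Lemma \ref{lem:balanced} says that
\begin{equation}\label{eq:dec}
\langle T\xi,\xi\rangle\le b^k\tr(T)\,|\xi|^2\qquad\text{for every decomposable }\xi\in\Lambda^kW.
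\end{equation}

Choose a measurable $\omega$-unitary frame $v_1,\dots,v_n$ tangent to the leaves. For a suitable positive measure on $P$ we have
$$\|\sigma\|^2=\int_P\sum_{|J|=k}|\sigma(v_J)|^2\qquad(\sigma\in\cH^k).$$
At a point $p$, the functional $\zeta\mapsto\mu(\zeta)(v_J)$ on $\Lambda^kW$ is the wedge product of $k$ evaluation functionals on $W$. It is therefore represented by a decomposable vector $\xi_{p,J}$, and
$$T=\int_P\sum_J\xi_{p,J}\,\xi_{p,J}^*.$$
Using \eqref{eq:dec}, we find
$$\tr(T^2)=\int_P\sum_J\langle T\xi_{p,J},\xi_{p,J}\rangle\le b^k\tr(T)\int_P\sum_J|\xi_{p,J}|^2=b^k\tr(T)^2.$$
By the Cauchy--Schwarz inequality, the rank of $T$ is at least $\tr(T)^2/\tr(T^2)\ge b^{-k}$. Letting $b\to k/q$ finishes the proof. \qed

\section{Forms of small rank}

In order to verify \eqref{eq:ss}, we need to understand the twisted 1-forms of small rank. Factorization theorems for equivariant maps on K\"ahler manifolds are well known in other settings (cf. \cite{Mo,DG}). We prove the version that we need.

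Let $V$ be a finite dimensional unitary representation of $\Gamma$, and let $a$ be a nonzero element of $H^0(X,\Omega^1_X\otimes V)$. Write $a=dF$ with $F\colon\wt X\to V$ holomorphic. Then $F$ is equivariant for an action of $\Gamma$ on $V$ by affine isometries, whose translation part is a cocycle representing the class of $a$. Let $\Lambda\subset U(V)\ltimes V$ be the image of $\Gamma$. Let $k$ be the generic rank of $dF$, and let $X^\circ\subset X$ be the Zariski open set where this rank is attained. Its preimage $\wt X^\circ$ is connected. In this section we assume that
\begin{equation}\label{eq:nondeg}
\text{the subspaces }\im(dF_x),\ x\in\wt X^\circ,\text{ span }V\text{ and have zero intersection.}
\end{equation}

\begin{lemma}\label{lem:killing}
Let $\xi(v)=Av+v_0$ be a vector field on $V$ with $A$ skew-Hermitian. If $\xi(F(x))\in\im(dF_x)$ for all $x$ in a nonempty open subset of $\wt X^\circ$, then $\xi=0$.
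\end{lemma}
\begin{proof}
By the identity theorem the condition holds on all of $\wt X^\circ$. The fields satisfying it thus form a real vector space $\mathfrak g$ preserved by $\Lambda$. By the second half of \eqref{eq:nondeg}, the map $\xi\mapsto A$ is injective on $\mathfrak g$. Hence $-\tr(AA')$ is a $\Lambda$-invariant inner product on $\mathfrak g$.

Let $\xi_j$ be an orthonormal basis, with linear parts $A_j$. The function $\sum_j|\xi_j\circ F|^2$ is plurisubharmonic and $\Gamma$-invariant, so it is constant. Its Levi form is $\sum_j|A_j\,dF|^2$, which must therefore vanish. By the first half of \eqref{eq:nondeg} every $A_j$ is zero, and so $\mathfrak g=0$.
\end{proof}

The kernel of $a$ defines a holomorphic foliation of codimension $k$ on $X^\circ$. In the rest of this section, leaves are those of this foliation. Around any point of $X^\circ$ there are coordinates $(z,y)\in\C^k\times\C^{n-k}$, lifted to $\wt X$, in which $F(z,y)=\psi(z)$ for an embedding $\psi$. Let $M\subset V$ be the image of $\psi$.

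\begin{lemma}\label{lem:plaques}
There are a polydisc $\Delta\subset\C^k$ about $0$ and an integer $N$, such that each leaf contains at most $N$ of the plaques $\{z=\mathrm{const}\}$ with $z\in\Delta$. In particular, the leaves are closed submanifolds of $X^\circ$.
\end{lemma}
\begin{proof}
Choose an open ball $B$ about $\psi(0)$, of radius $\delta$, such that $M\cap B$ is closed in $B$. Choose $\Delta$ so that $\psi(\Delta)$ lies within distance $\delta/4$ of $\psi(0)$. Let $\cG$ be the set of $g\in\Lambda$ that carry the germ $(M,\psi(z))$ to the germ $(M,\psi(z'))$ for some $z,z'\in\Delta$.

Along a leaf in $\wt X^\circ$, both the value of $F$ and the germ of its image are constant. So if the plaques of $z,z'\in\Delta$ lie on one leaf of $X^\circ$, then $\psi(z')\in\cG\psi(z)$. It suffices to prove that $\cG$ is finite.

For $g\in\cG$, the set $g\psi(\Delta)$ lies within distance $3\delta/4$ of $\psi(0)$. Thus $\cG$ is relatively compact in $U(V)\ltimes V$. Moreover, $(g\psi)^{-1}(M\cap B)$ is an analytic subset of $\Delta$ with nonempty interior, so $g\psi(\Delta)\subset M$.

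If $\cG$ is infinite, there are $g_j\in\cG$ converging to an isometry $g$, with $g_j\ne g$. Then $g\psi(\Delta)$ is also contained in $M$, and it is open in $M$ for dimension reasons. Write $g_jg^{-1}=\exp(\xi_j)$ with $\xi_j\to0$. After passing to a subsequence, $\xi_j/|\xi_j|$ converges to some $\xi\ne0$. Each $\exp(\xi_j)$ maps $g\psi(\Delta)$ into $M$, so $\xi$ is tangent to $M$ along $g\psi(\Delta)$. This contradicts Lemma \ref{lem:killing}.
\end{proof}

\begin{prop}\label{prop:leaves}
Suppose that \eqref{eq:nondeg} holds.
\begin{enumerate}
\item For almost every $z\in\Delta$, the closure $Z_z$ of the leaf $L_z$ through the plaque of $z$ is an irreducible subvariety of $X$ of codimension $k$, and $\pi_1(Z_z^\nu)$ has trivial image in $\Lambda$.
\item If $k=1$, there is a fibration $f$ such that $N_f$ acts trivially on $V$ and the class of $a$ comes from $H^1(\Gamma_f,V)$.
\end{enumerate}
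\end{prop}
\begin{proof}
(1) The pullback under $F$ of the flat K\"ahler form of $V$ descends to a smooth form $\theta$ on $X$. Its power $\theta^k$ defines a holonomy invariant transverse measure $\tau$, which has a positive smooth density on $\Delta$. Take a countable Borel partition of $X^\circ$ subordinate to foliation charts. Any given plaque belongs to $L_z$ for at most $N$ values of $z\in\Delta$. So holonomy invariance and Fubini's theorem in each chart give
$$\int_\Delta\Big(\int_{L_z}\omega^{n-k}\Big)\,d\tau(z)\le N\int_X\theta^k\wedge\omega^{n-k}<\infty.$$
Hence almost every $L_z$ has finite volume. By Bishop's theorem \cite{Bi}, a closed analytic subset of $X^\circ$ of pure dimension and finite volume has analytic closure in $X$. The closure $Z_z$ is irreducible because $L_z$ is smooth and connected.

The map $F$ induces a constant map on the universal cover of $Z_z^\nu$. The image of $\pi_1(Z_z^\nu)$ in $\Lambda$ therefore fixes a point of the orbit $\Lambda\psi(z)$. By \eqref{eq:nondeg} and the identity theorem, $\psi(\Delta)$ lies in no proper affine subspace. So each of the countably many $g\in\Lambda\setminus\{1\}$ fixes $\psi(z)$ only for a null set of $z$. This proves (1).

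(2) If $Z_z$ meets $Z_{z'}$, then $\Lambda\psi(z)=\Lambda\psi(z')$ by the continuity of $F$. Thus (1) provides uncountably many pairwise disjoint invariant hypersurfaces $Z_z$. A singular holomorphic foliation of codimension one on a compact complex manifold with infinitely many invariant hypersurfaces has a meromorphic first integral \cite{Gh}.

Resolve this first integral on a modification $X'\to X$, and let $f'\colon X'\to C$ be its Stein factorization. All but finitely many of our $Z_z$ are images of entire fibers of $f'$. If a fiber of $X'\to X$ dominated $C$, they would have a common point. So $f'$ descends to a fibration $f\colon X\to C$, and some $Z_z$ is a smooth fiber of $f$. By (1), the affine action of $\Gamma$ factors through $\Gamma_f$, which is the claim.
\end{proof}

\section{The square root bound and finite covers}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:main}}
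We may assume $\Sigma\ne\emptyset$. For each $\rho$, choose a complement $W_\rho$ of $H^{1,0}(\rho)\cap H^1_{\fib}(X,V_\rho)$ in $H^{1,0}(\rho)$. Complex conjugation exchanges $H^1_{\fib}(X,V_\rho)$ and $H^1_{\fib}(X,V_{\bar\rho})$. So \eqref{eq:hodge} gives
\begin{equation}\label{eq:e}
e(\rho)\le\dim W_\rho+\dim W_{\bar\rho}.
\end{equation}
Let $W:=\bigoplus_{\rho\in\Sigma}W_\rho\otimes V_\rho^*$ and $q:=\dim W$. We claim that
\begin{equation}\label{eq:q}
q\le2\sqrt{r\,\|\Sigma^2\|}.
\end{equation}
This is clear if $q\le1$, so let $q\ge2$.

Suppose that $W$ has a subspace of rank one and of dimension greater than $q/2$. Let $U$ be a maximal such subspace. For $g\in K$, the spaces $U$ and $gU$ share a nonzero form. All their elements are proportional to this form on a dense open set, so $U+gU$ has rank one. Hence $U$ is $K$-invariant, say $U=\bigoplus U_\rho\otimes V_\rho^*$.

Bases of the spaces $U_\rho$ assemble into a holomorphic 1-form $a$ of generic rank one, with values in
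$$V:=\bigoplus_\rho V_\rho^{\oplus\dim U_\rho},\qquad\dim V=\dim U\ge2.$$
The components of $a$ are the restrictions of a basis of $U$ to $\wt X\times\{1\}$. They are linearly independent by Lemma \ref{lem:rank}, so the lines $\im(a_x)$ span $V$. As $\dim V\ge2$ these lines are not all equal, and \eqref{eq:nondeg} holds. Part (2) of Proposition \ref{prop:leaves} gives $U_\rho\subset H^1_{\fib}(X,V_\rho)$ for all $\rho$. This contradicts the choice of the $W_\rho$.

Therefore \eqref{eq:ss} holds for $k=2$, and $\dim W^2\ge q^2/4$ by Proposition \ref{prop:products}. On the other hand, \eqref{eq:mult} shows that
$$W^2\subset\bigoplus_{\tau\in\Sigma^2}\Big(H^{2,0}(\tau)\cap\im H^2(\Gamma,V_\tau)\Big)\otimes V_\tau^*.$$
By \eqref{eq:cells}, the right hand side has dimension at most $r\|\Sigma^2\|$. This proves \eqref{eq:q}. The same bound holds for the set of conjugates of $\Sigma$, and the theorem follows from \eqref{eq:e}. \qed

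\subsection{Proof of Theorem \ref{thm:galois}}
Take $K=G$, and let $\Sigma$ consist of all its irreducible representations. Then $\|\Sigma^2\|=|G|$, and Theorem \ref{thm:main} is the first inequality. The second one follows from
$$\sum_{e(\rho)\ne0}d_\rho^2\le D\sum_\rho d_\rho\,e(\rho).$$
The following example shows that the exponent is optimal. \qed

\medskip
\noindent\textbf{Example}. Let $C$ be a curve of genus $3$ with a fixed point free involution $\iota$. The automorphism $(x,y)\mapsto(y,\iota x)$ generates a free action of $\mathbb Z/4$ on $C\times C$. Let $X$ be the quotient. Let $C'\to C$ be the cover given by a characteristic subgroup of $\pi_1(C)$ of index $m$, which can be arbitrarily large. Then $X_G:=C'\times C'$ is a Galois cover of $X$ with
$$|G|=4m^2,\qquad b_1(X_G)=8m+4.$$

Let $\rho$ be an irreducible representation of $G$, trivial on some $N_f$, with $H^1(\Gamma_f,V_\rho)\ne0$. Let $X_G\to B$ be the Stein factorization of the pullback of $f$. It is $G$-equivariant. A nonzero class gives a copy of $V_\rho^*$ in $H^1(X_G,\C)$ that vanishes on the smooth fibers over $B$, and hence lies in $H^1(B,\C)$.

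If $B$ had genus at least $2$, then $X_G\to B$ would factor through one of the two projections. This is impossible, because $G$ exchanges them. So $B$ is an elliptic curve, and $\rho$ is a character with $\rho^{12}=1$. As $\Gamma$ has finitely many such characters, $b_1^{\fib}(X_G)$ is bounded independently of $m$. Thus
$$b_1(X_G)-b_1^{\fib}(X_G)=4\sqrt{|G|}+O(1).$$

\subsection{Proof of Theorem \ref{thm:gap}}
In case (1), the preimages of the finite index subgroups of the surface group give covers with linear growth. In particular, (2) fails.

Suppose that (1) does not hold. Then $X'$ has no fibration over a curve of genus at least $2$. By the Castelnuovo--de Franchis theorem (cf. \cite{Cat}), every rank one subspace of $W:=H^0(X',\Omega^1_{X'})$ is a line. Let $q:=\dim W$, so that $b_1(X')=2q$. We may assume $q\ge2$. Apply Proposition \ref{prop:products} to $X'$, with $K$ trivial and $k=2$. Since $\pi_1(X')$ has a presentation with $rd$ relations, we get $q^2/4\le\dim W^2\le rd$. \qed

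\section{Connected groups}

Let $K$ be connected, of rank $l\ge1$ and with $u$ positive roots, so that $\dim K=l+2u$. Let $\Sigma_R$ be the set of dominant weights with $|\lambda|\le R$. Its cardinality has order $R^l$, and $d_\lambda=O(R^u)$ on it by Weyl's dimension formula. All weights of $V_\lambda$ have norm at most $|\lambda|$, so $\Sigma_R^k\subset\Sigma_{kR}$. For fixed $k$ we therefore have
\begin{equation}\label{eq:doubling}
\|\Sigma_R^k\|=O\big(R^{\dim K}\big).
\end{equation}

\subsection{Proof of Theorem \ref{thm:GV}}
Theorem \ref{thm:main} and \eqref{eq:doubling} give the first claim,
$$\sum_{\lambda\in\Sigma_R}d_\lambda\,e(\lambda)=O\big(R^{u+l/2}\big).$$
Fix $\epsilon>0$. If $\lambda\in\Sigma_R$ has distance at least $\epsilon R$ from every wall of the Weyl chamber, then $d_\lambda\ge c_\epsilon R^u$ with $c_\epsilon>0$. So only $O_\epsilon(R^{l/2})$ of these weights have $e(\lambda)\ne0$. The number of the remaining weights is $O(\epsilon R^l+R^{l-1})$. Letting $R\to\infty$ and then $\epsilon\to0$ proves the density statement.

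If $K$ is simple and $\lambda\ne0$, the kernel of the action of $K$ on $V_\lambda$ is central. Under the hypothesis of the theorem no $N_f$ acts trivially on $V_\lambda$, so $e(\lambda)=h^1(X,V_\lambda)$. For $SU(2)$ we get
$$\sum_{1\le k\le R}(k+1)\,h^1(X,\Sym^k\C^2)=O(R^{3/2}).$$
There are thus $O(\sqrt R)$ nonzero terms with $R/2<k\le R$, and the last claim follows by summing over dyadic intervals. \qed

\subsection{Proof of Theorem \ref{thm:finite}}
Since $\varphi(\Gamma)$ is infinite, we have $s\ge1$.

\begin{lemma}\label{lem:bigrank}
If $K$ is simple and $d_\lambda>n$, then every nonzero $a\in H^{1,0}(\lambda)$ has generic rank at least $s$.
\end{lemma}
\begin{proof}
The span and the intersection in \eqref{eq:nondeg} are invariant under $\Gamma$, and hence under $K$. The first is nonzero and the second has dimension at most $n<d_\lambda$. So \eqref{eq:nondeg} holds by irreducibility. Let $k$ be the generic rank of $a$. Part (1) of Proposition \ref{prop:leaves} gives subvarieties $Z$ of codimension $k$, covering a set of positive measure, such that $\pi_1(Z^\nu)$ acts trivially on $V_\lambda$. The action of $K$ on $V_\lambda$ has finite kernel, so $\varphi(\pi_1(Z^\nu))$ is finite. Hence $s\le k$.
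\end{proof}

Only finitely many $\lambda$ have $d_\lambda\le n$, and $\Sigma_R$ is closed under conjugation. By \eqref{eq:hodge}, it suffices to bound the dimension $q$ of
$$W:=\bigoplus_{\lambda\in\Sigma_R,\ d_\lambda>n}H^{1,0}(\lambda)\otimes V_\lambda^*.$$
Assume $q>0$, and let $c\ge q/n$ be the maximum of $\dim U/\rk(U)$ over the nonzero subspaces $U\subset W$. The function $c\rk(U)-\dim U$ is nonnegative, and it is submodular by Lemma \ref{lem:rank}. So the subspaces on which it vanishes are closed under sums. The largest of them, which we now call $U$, is nonzero and $K$-invariant.

By Lemma \ref{lem:bigrank} we have $\rk(U)\ge s$, and hence $\dim U\ge cs$. Every subspace $U'\subset U$ then satisfies
$$\dim U'\le c\rk(U')\le\frac{\dim U}s\,\rk(U').$$
Thus Proposition \ref{prop:products} applies to $U$ with $k=s$. Together with \eqref{eq:cells}, \eqref{eq:mult} and \eqref{eq:doubling}, it gives
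$$\Big(\frac qn\Big)^s\le\Big(\frac{\dim U}s\Big)^s\le\dim U^s\le c_s\|\Sigma_R^s\|=O\big(R^{\dim K}\big).$$
This proves the first claim.

For the second, note that some coordinate of $\lambda$ in the basis of fundamental weights is at least a fixed positive multiple of $|\lambda|$. At least $\kappa(K)$ factors of Weyl's dimension formula involve this coordinate, and all factors are at least $1$. So $d_\lambda\ge c'|\lambda|^{\kappa(K)}$ for a constant $c'>0$. If $\lambda\neq0$ and $H^1(X,V_\lambda)\ne0$, the first claim with $R=|\lambda|$ gives
$$|\lambda|^{\kappa(K)}=O\big(|\lambda|^{\dim K/s}\big).$$
This bounds $|\lambda|$ when $s>\dim K/\kappa(K)$. For $SU(m)$ we have $\dim K=m^2-1$ and $\kappa(K)=m-1$. \qed

\appendix
\section{The Khovanskii--Teissier inequality along the leaves}

We adapt the analytic proof of the Khovanskii--Teissier inequalities (cf. \cite{Gr2}) to the foliated manifold $P$ of Section \ref{sec:recap}. The leafwise Laplace equation need not be solvable, but approximate solutions are enough.

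\begin{lemma}\label{lem:index}
Let $\theta_0,\dots,\theta_{n-2}$ be closed positive definite leafwise $(1,1)$-forms on $P$, and let $\Omega:=\theta_1\wedge\dots\wedge\theta_{n-2}$. For every closed real leafwise $(1,1)$-form $\eta$,
$$\int_P\eta^2\wedge\Omega\cdot\int_P\theta_0^2\wedge\Omega\le\Big(\int_P\eta\wedge\theta_0\wedge\Omega\Big)^2.$$
\end{lemma}
\begin{proof}
Let $\nu:=\theta_0^2\wedge\Omega$, viewed also as a measure on $P$, and write $\eta\wedge\theta_0\wedge\Omega=h\nu$. After subtracting a multiple of $\theta_0$ from $\eta$ we may assume $\int_Ph\nu=0$. We must then show that $\int_P\eta^2\wedge\Omega\le0$.

Let $J$ be the complex structure on leafwise 1-forms, with the sign for which $\beta\wedge J\beta\ge0$, and let $d^c:=Jd$ on functions. The formula
$$\langle\beta,\beta'\rangle\,\nu=\beta\wedge J\beta'\wedge\theta_0\wedge\Omega$$
defines a metric on real leafwise 1-forms. If $d^*$ is the formal adjoint of $d$, Stokes' formula gives
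$$dd^cv\wedge\theta_0\wedge\Omega=-(d^*dv)\,\nu\qquad(v\in C^\infty(P)).$$

By Chernoff's theorem \cite{Ch}, all powers of a formally self-adjoint first order differential operator on a compact manifold are essentially self-adjoint on smooth sections. Ellipticity is not required. Applying this to the square of $(v,\beta)\mapsto(d^*\beta,dv)$, we see that $d^*d$ is essentially self-adjoint on $C^\infty(P)$. The orthogonal complement of its image in $L^2(P,\nu)$ is therefore the kernel of its closure.

An element of this kernel is a limit of smooth functions $v_j$ with $d^*dv_j\to0$, and so with $dv_j\to0$. Its pullback to $\wt X\times K$ is thus a function on $K$ alone. This function is invariant under the dense subgroup $\varphi(\Gamma)$, so it is constant. We conclude that $h$ lies in the closure of $d^*d(C^\infty(P))$.

Alexandrov's inequality for mixed discriminants \cite{Al} states that, at each point, a real $(1,1)$-form $\eta'$ with $\eta'\wedge\theta_0\wedge\Omega=h'\nu$ satisfies $\eta'^2\wedge\Omega\le h'^2\nu$. Applying it to $\eta'=\eta+dd^cv$, we get
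$$\int_P\eta^2\wedge\Omega=\int_P(\eta+dd^cv)^2\wedge\Omega\le\int_P(h-d^*dv)^2\,\nu.$$
The right hand side can be made arbitrarily small.
\end{proof}

\begin{prop}\label{prop:KT}
Let $\eta,\theta$ be closed semipositive leafwise $(1,1)$-forms on $P$, let $1\le k\le n$, and put $m_j:=\int_P\eta^j\wedge\theta^{k-j}\wedge\omega^{n-k}$. Then
$$m_k\,m_0^{k-1}\le m_1^k.$$
\end{prop}
\begin{proof}
By adding $\epsilon\omega$ to both forms and letting $\epsilon\to0$, we may assume that they are positive definite. Then all $m_j$ are positive. For $0<j<k$, apply Lemma \ref{lem:index} with $\theta_0=\theta$ and $\Omega=\eta^{j-1}\wedge\theta^{k-j-1}\wedge\omega^{n-k}$. It gives $m_{j+1}m_{j-1}\le m_j^2$. The ratios $m_{j+1}/m_j$ are thus non-increasing, and $m_k/m_0\le(m_1/m_0)^k$.
\end{proof}

\end{document}
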